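\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\title{Stiefel--Whitney homology classes are not topological invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\bV}{{\mathbf V}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
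\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
We show that Sullivan's Stiefel--Whitney homology classes of an Euler space depend on its PL structure. For every $i\geq 2$ there are two homeomorphic compact Euler polyhedra, one with $w_i=0$ and one with $w_i\neq 0$.

The Euler condition is the numerical shadow of local Poincar\'e duality. We also show that the classes are preserved when this duality holds at the chain level, compatibly with the homeomorphism. In particular they are topological invariants of complex projective varieties.
\end{abstract}

\section{Introduction}

Stiefel conjectured that the sum of all $i$-simplices in the barycentric subdivision of a closed smooth $n$-manifold is a mod 2 cycle, Poincar\'e dual to the Stiefel--Whitney class of degree $n-i$. A proof is given by Halperin and Toledo \cite{HT}. Sullivan \cite{Sullivan} observed that the sum is a cycle as soon as the link of every point has even Euler characteristic, and he proved that real analytic spaces have this property. Such polyhedra are called (mod 2) \emph{Euler spaces}, and a compact one has \emph{Stiefel--Whitney homology classes}
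$$
w_i(X)\in H_i(X;\F).
$$
An Euler space is \emph{integral} if $\chi(X,X-x)=(-1)^{\dim X}$ for all $x$. The theory of these classes was developed by Akin \cite{Akin}, Fulton and MacPherson \cite{FM}, and Fu and McCrory \cite{FuMc}.

The Euler condition involves only local homology, so it is topological. The classes, however, are defined by a triangulation. This raises the question which Novikov answered for rational Pontryagin classes: does a homeomorphism preserve them? For $w_0$, which records the Euler characteristic, it does. For manifolds it does, by the theorems of Thom and Wu, and the same holds for mod 2 homology manifolds (Taylor \cite{Taylor}, Veljan \cite{Veljan}). In these cases the classes are even homotopy invariants. Matsui and Sato \cite{MS} showed that homotopy invariance fails for general Euler spaces. As far as we know, the question for homeomorphisms has remained open. We answer it in the negative.

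The Euler condition can be phrased in the setting of Davis and Rovi \cite{DR}. Using the dual cell decomposition of a simplicial complex $K$, they prove that Ranicki's duality $T$ on $K$-based chain complexes \cite{bluebook} satisfies $T^2\simeq \mathrm{Id}$. A complex which is equivalent to its $T$-dual satisfies Poincar\'e duality at every simplex. A polyhedron is an Euler space exactly when its chain complex and the $T$-dual have the same Euler characteristic mod 2 at every simplex. So the issue is whether numerical local duality is as rigid as local duality itself. We show that chain-level duality gives topological invariance, and we use a surgery obstruction to build a counterexample.

The counterexample draws on several older ideas. As in Milnor's counterexample to the Hauptvermutung \cite{Milnor}, the homeomorphism comes from compactifying a PL homeomorphism of open spaces. Anderson and Hsiang \cite{AH} discovered the role of negative $K$-theory in the topology of polyhedra. We do surgery one stratum at a time, following Browder and Quinn \cite{BQ}, and we detect the result by the semicharacteristic, as studied by Lee \cite{Lee} and Davis \cite{Davis}. The new ingredient is a surgery obstruction for a product of two dihedral groups and $\Z^2$ whose transfers to the two factors have different semicharacteristics. The positive result uses Wu classes in the manner of Ranicki \cite{ats}, Goresky \cite{Goresky}, and Goresky and Pardon \cite{GP}.

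Here is the plan. Section \ref{sec:euler} relates Euler spaces to chain duality, and Section \ref{sec:local} proves the invariance theorem. Section \ref{sec:tori} reduces the counterexample to finding a cobordism of odd Euler characteristic which becomes trivial after multiplication by a torus. Section \ref{sec:semi} contains the algebra and Section \ref{sec:dissected} describes the spaces. Section \ref{sec:surgery} carries out the surgery and proves the main theorem.

\begin{theorem}\label{main}
For every $i\geq 2$ there are homeomorphic compact Euler spaces $X$ and $X'$ of dimension $i+12$ with
$$
w_i(X)=0,\qquad w_i(X')\neq 0.
$$
In dimension $i+20$ there are such examples which are integral Euler spaces and orientable pseudomanifolds.
\end{theorem}

\begin{theorem}\label{complex}
A homeomorphism between complex projective varieties preserves all Stiefel--Whitney homology classes.
\end{theorem}

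By \cite{FuMc}, Theorem \ref{complex} implies that the mod 2 Chern--Schwartz--MacPherson classes are topological invariants. We do not decide the invariance of $w_1$, nor whether the spaces in Theorem \ref{main} can be real algebraic varieties.

\section{Euler functions}\label{sec:euler}

Homology has coefficients in $\F$. We write $cY$ and $\Sigma Y$ for the cone and the suspension of $Y$, and $1_Y$ for its indicator function.

Let $K$ be a finite simplicial complex. A \emph{function} on $K$ assigns an element of $\F$ to each simplex. We regard it as a function on $|K|$ which is constant on open simplices. Put
$$
\int\varphi=\sum_\sigma\varphi(\sigma),\qquad
(\partial\varphi)(\sigma)=\sum_{\tau>\sigma}\varphi(\tau).
$$
Thus $\int$ is integration with respect to the Euler characteristic, and $\partial\varphi(x)$ is the integral of $\varphi$ over the link of $x$. Neither depends on the subdivision, and $\partial$ is local, so it also makes sense on noncompact polyhedra.

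Let $C$ be a finite chain complex in the category $\Z(K^{\mathrm{op}})$-mod of \cite{DR}, and let $\chi_C(\sigma)$ be the total rank of $C(\sigma)$ mod 2. Every function arises in this way. By definition, $TC(\sigma)$ is a shift of the dual of $\bigoplus_{\tau\geq\sigma}C(\tau)$. Hence
$$
\chi_{TC}=(1+\partial)\chi_C,
$$
and the equivalence $T^2C\simeq C$ of \cite[Theorem 1]{DR} gives $\partial^2=0$.

\begin{definition}
A function $\varphi$ is \emph{Euler} if $\partial\varphi=0$, and a \emph{boundary} if it has the form $\partial\psi$. Thus $Y$ is an Euler space when $1_Y$ is Euler. An \emph{Euler space with boundary} is a polyhedron $Y$ with a collared closed subpolyhedron $\partial Y$ such that $Y-\partial Y$ is Euler. It satisfies $\partial 1_Y=1_{\partial Y}$.
\end{definition}

Define a chain in the barycentric subdivision by
$$
s_i(\varphi)=\sum_{\sigma_0<\dots<\sigma_i}\varphi(\sigma_i)\,\overline\sigma_0\cdots\overline\sigma_i .
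$$
There are an even number of ways to insert a simplex below $\sigma_0$, or between two consecutive terms. So the simplicial boundary of $s_{i+1}(\varphi)$ is $s_i(\partial\varphi)$. An Euler function therefore has classes $w_i(\varphi)=[s_i(\varphi)]$, which are additive and vanish on boundaries. By definition $w_i(Y)=w_i(1_Y)$.

We use the following standard facts \cite{Sullivan,Akin,FM}. The classes do not depend on the choice of PL triangulation. If $f$ is a PL map of compact polyhedra and $(f_*\varphi)(y)=\int_{f^{-1}y}\varphi$, then $f_*$ commutes with $\partial$ and $f_*w_i(\varphi)=w_i(f_*\varphi)$.

\begin{example}\label{product}
Let $Y$ be a compact Euler space and $i\geq 1$. The class $w_i(Y\times S^i)$ projects to $\chi(Y)[S^i]$ in $H_i(S^i)$ and to $\chi(S^i)w_i(Y)=0$ in $H_i(Y)$. So it vanishes if $Y$ is connected and $\chi(Y)$ is even.
\end{example}

\section{Local Poincar\'e duality}\label{sec:local}

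A $K$-based complex cannot be transported by a homeomorphism, but a sheaf can. We therefore use the sheaf form of a $K$-based symmetric Poincar\'e complex. Sheaves are sheaves of $\F$-vector spaces, and \emph{constructible} means constructible for some PL triangulation. Let $\omega_X$ be the dualizing complex of a compact polyhedron $X$, so that $H^{-j}(X;\omega_X)=H_j(X)$. Write $\int:H_*(X)\to\F$ for the augmentation. Let $W$ be the standard free resolution of $\F$ over $\F[C_2]$, and put $D_2\cF=W\otimes_{C_2}(\cF\otimes\cF)$.

\begin{definition}
A \emph{Poincar\'e sheaf} of dimension $n$ on $X$ is a bounded constructible complex $\cF$ with a morphism $\mu:D_2\cF\to\omega_X[-n]$ in the derived category, such that the underlying product $\cF\otimes\cF\to\omega_X[-n]$ identifies $\cF$ with its shifted Verdier dual.
\end{definition}

Let $\chi_\cF$ be the stalkwise Euler characteristic mod 2. Verdier duality exchanges the constant sheaves on an open simplex and on its closure, up to shift, so it too acts on functions by $1+\partial$. Hence $\chi_\cF$ is Euler for a Poincar\'e sheaf.

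A class $x\in H^j(X;\cF)$ is a morphism $\F[-j]\to\cF$. Since $D_2(\F[-j])=\bigoplus_{r\geq0}\F[r-2j]$, the composite $\mu\circ D_2x$ is a sequence of homology classes, of which the first is $x\cdot x$. Let $\Sq x$ be their sum. The same construction applies over open subsets and with supports. As for ordinary Steenrod squares, $\Sq$ is additive, and the diagonal of $W$ gives the Cartan formula
$$
\Sq(ax)=\Sq(a)\Sq(x)
$$
for ordinary cohomology classes $a$. By duality there is a unique $v\in H^*(X;\cF)$ with $\int v\cdot x=\int\Sq x$ for all $x$. Put
$$
u(\cF)=v\cdot v\in H_*(X).
$$
No triangulation enters this definition. If $n$ is even, the middle component of $v$ is the characteristic element of the nonsingular form on $H^{n/2}(X;\cF)$, so its square is the rank mod 2. All other contributions to $\int v\cdot v$ cancel in pairs, as do the other Betti numbers. Thus, for every $n$,
\begin{equation}\label{wu}
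\int u(\cF)=\chi(H^*(X;\cF))=\int\chi_\cF .
\end{equation}
If $f:X\to M$ is PL, the trace $Rf_*\omega_X\to\omega_M$ makes $Rf_*\cF$ a Poincar\'e sheaf. It has the same cohomology as $\cF$, and its products and squares are obtained by applying $f_*$. So $u(Rf_*\cF)=f_*u(\cF)$ and $\chi_{Rf_*\cF}=f_*\chi_\cF$.

Let $M$ be a closed smooth manifold with a smooth triangulation $K$. A \emph{test map} is a smooth map $g:N\to M$ from a closed manifold which is transverse to all simplices.

\begin{lemma}\label{test}
If $\cG$ is a Poincar\'e sheaf constructible for $K$ and $g$ is a test map, then $\int_Ng^*\chi_\cG$ depends only on $g$ and $u(\cG)$.
\end{lemma}

\begin{proof}
On a manifold the dualizing complex is a shift of $\F$, so we regard $u$ as an ordinary cohomology class. The pullback of $\cG$ to $M\times S^m$ is a Poincar\'e sheaf. By the K\"unneth and Cartan formulas, its classes $v$ and $u$ are pulled back from $M$. Since $g$ lifts to an embedding in $M\times S^m$ for large $m$, we may assume that $g$ is an embedding transverse to the strata.

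By transversality $g^*$ commutes with duality up to shift \cite[Section 5.4]{KS}, so $g^*\cG$ is a Poincar\'e sheaf. Let $v_N$ be its Wu class. Let $\nu$ be the normal bundle, $t$ its Thom class, and $b=\Sq^{-1}w(\nu)$. A class $y\in H^*(N;g^*\cG)$ extends to a class $\wt y$ on a neighborhood of $N$, and
$$
\int_Ng^*v\cdot y=\int_Mv\cdot t\wt y=\int_M\Sq(t\wt y)=\int_Nw(\nu)\Sq y=\int_N\Sq(by)=\int_Nbv_N\cdot y.
$$
Hence $v_N=b^{-1}g^*v$. By \eqref{wu}, $\int_Ng^*\chi_\cG=\int_Nb^{-2}g^*u(\cG)$.
\end{proof}

\begin{lemma}\label{detect}
An Euler function $\psi$ on $K$ with $\int_Ng^*\psi=0$ for all test maps is a boundary.
\end{lemma}

\begin{proof}
The boundaries are spanned by the functions $1_{\partial\sigma}$. These satisfy the hypothesis, because $g^{-1}(\partial\sigma)$ bounds the manifold with corners $g^{-1}(\sigma)$. Suppose the support of $\psi$ has dimension $j$. The values of $\psi$ on the $j$-simplices form a cycle. By hypothesis it has zero intersection number with every test map of complementary dimension. All mod 2 homology classes are represented by manifolds \cite{Thom}, so the cycle bounds a simplicial chain $c$. Regarding $c$ as a function, $\psi+\partial c$ has support of smaller dimension. The lemma follows by induction.
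\end{proof}

\begin{theorem}\label{invariance}
Let $h:X\to X'$ be a homeomorphism of compact polyhedra, and let $\cF$ be a Poincar\'e sheaf on $X$ such that $\cF'=h_*\cF$ is constructible. Then $h_*w_i(\chi_\cF)=w_i(\chi_{\cF'})$ for all $i$.
\end{theorem}

\begin{proof}
Let $M$ be the double of a smooth regular neighborhood of $X'$ in a Euclidean space. There is a PL map $f':X'\to M$ which is injective on homology. Choose a PL map $f:X\to M$ homotopic to $f'h$. Since $u(\cF')=h_*u(\cF)$, the Poincar\'e sheaves $Rf_*\cF$ and $Rf'_*\cF'$ have the same class $u$. By Lemmas \ref{test} and \ref{detect}, $f_*\chi_\cF+f'_*\chi_{\cF'}$ is a boundary. Thus $f'_*h_*w_i(\chi_\cF)=f'_*w_i(\chi_{\cF'})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Let $Y$ be a projective variety of pure real dimension $n$, and let $IC_Y$ be its middle intersection complex over $\F$. It is algebraically constructible, self-dual, and topologically invariant \cite{GM}. It has no negative self-extensions, and its endomorphisms are determined on the regular part \cite{BBD}. Hence $R\mathrm{Hom}(IC_Y\otimes IC_Y,\omega_Y[-n])$ has no negative cohomology, and the intersection product is a $C_2$-invariant class of degree zero. The product therefore extends over $D_2IC_Y$. So $IC_Y$ is a Poincar\'e sheaf.

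Let $h:X\to X'$ be a homeomorphism of projective varieties. Call an $\F$-valued function $\varphi$ on $X$ \emph{good} if both $\varphi$ and $\varphi h^{-1}$ are algebraically constructible. Given a nonzero good function, let $Y$ be the union of the top-dimensional components of the closure of $\{\varphi\neq0\}$. This is the set where that closure has maximal local dimension, so $h(Y)$ is a subvariety as well. Hence $\chi_{IC_Y}$ is good, and $\varphi+\chi_{IC_Y}$ has support of smaller dimension. By induction $1_X$ is a sum of such functions $\chi_{IC_Y}$. Theorem \ref{invariance} applies to each of them.
\end{proof}

\section{From tori to spheres}\label{sec:tori}

Let $V$ be a compact Euler space with boundary $F\sqcup F'$, and let $T^k=\R^k/\Z^k$.

\begin{definition}
The cobordism $V$ is \emph{trivial over $T^k$} if there are
\begin{enumerate}
\item a PL homeomorphism $h:F\times T^k\to F'\times T^k$,
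\item a compact Euler space $U$ with boundary $(V\times T^k)\cup(F\times T^k\times I)$, where $(z,0)$ is glued to $z$ and $(z,1)$ to $h(z)$, and
\item a map $q:U\to T^k$ extending the projection of $V\times T^k$.
\end{enumerate}
\end{definition}

Multiplying by a circle shows that triviality over $T^k$ implies triviality over $T^{k+1}$.

\begin{proposition}\label{reduction}
Let $i\geq1$. Suppose that $\chi(F)$ is even, $\chi(V)$ is odd, and $V$ is trivial over $T^{i+1}$. Then $\Sigma F\times S^i$ is homeomorphic to a compact Euler space $X'$ with $w_i(X')\neq0$.
\end{proposition}

\begin{proof}
Put $k=i+1$. Pulling back the universal cover of $T^k$ gives a proper map $\wt q:\wt U\to\R^k$. We have
$$
\partial\wt U=(V\times\R^k)\cup(F\times\R^k\times I),
$$
where the last gluing is by a PL homeomorphism $\wt h:F\times\R^k\to F'\times\R^k$. Use the maximum norm on $\R^k$. By equivariance and compactness there is a constant $a$ with $|\wt q(y,x,t)-x|\leq a$ on $F\times\R^k\times I$. In particular $\wt h$ moves the $\R^k$-coordinate by at most $a$.

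Let $D\subset D'$ be the cubes about the origin of radii $r>a$ and $r'>r+a$, with boundaries $S$ and $S'$. Put $A=(F'\times D')-\wt h(F\times\mathring D)$. Attach $cF\times S$ and $cF'\times S'$ to $\wt U$ along $F\times S$ and $F'\times S'$, and extend $\wt q$ by the projections. Call the result $U^+$. It contains the compact polyhedra
\begin{align*}
X'&=(cF\times S)\cup(F\times S\times I)\cup A\cup(cF'\times S'),\\
X''&=(cF\times S)\cup(V\times S)\cup\bigl(F'\times(D'-\mathring D)\bigr)\cup(cF'\times S').
\end{align*}
Both miss $\wt q^{\,-1}(0)$, and $X''$ is PL homeomorphic to $(cF\cup V\cup cF')\times S^i$.

We first identify the topological type of $X'$. Identify $(cF'-\text{apex})\times S'$ radially with $F'\times(\R^k-\mathring D')$. Then $A\cup(cF'\times S')$ is the compactification of $\wt h(F\times(\R^k-\mathring D))$ by the sphere of directions in $\R^k$. A bounded displacement does not change limiting directions. So $\wt h$ extends to a homeomorphism from the corresponding compactification of $F\times(\R^k-\mathring D)$, which is $cF\times S$. Hence $X'$ is homeomorphic to $\Sigma F\times S^i$. It is Euler because $\chi(F)$ is even.

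Next we compare $X'$ with $X''$. Let
$$
\varphi=1_{V\times D}+1_{F\times D\times I}+1_{F\times D}+1_{F'\times D}+1_{F\times S\times I}.
$$
Each term is the indicator function of an Euler space with boundary. Adding up the five boundaries gives
$$
\partial\varphi=1_{V\times S}+1_{F\times S\times I}+1_{F'\times D}+1_{\wt h(F\times D)}=1_{X'}+1_{X''}.
$$
Where $|\wt q|<r-a$, the function $\varphi$ equals $1_{\partial\wt U}$. Let $B\subset\wt U$ be a compact polyhedral neighborhood of $\wt q^{\,-1}(0)$. Then $\varphi+\partial1_B$ has compact support and vanishes near $\wt q^{\,-1}(0)$. Since $\partial^2=0$, its boundary is still $1_{X'}+1_{X''}$. So $w_i(X')$ and $w_i(X'')$ agree in the homology of $U^+-\wt q^{\,-1}(0)$.

By Example \ref{product}, their common image in $H_i(\R^k-0)=\F$ is
$$
\chi(cF\cup V\cup cF')=2+\chi(V)-\chi(\partial V).
$$
This is odd, because $\chi(\partial V)\equiv\int\partial1_V=0$.
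\end{proof}

\section{The semicharacteristic}\label{sec:semi}

We use Ranicki's algebraic surgery \cite{ats}. Group rings have the involution $g\mapsto g^{-1}$. Let $L^h_n(\Gamma)$ and $L^p_n(\Gamma)$ be the cobordism groups of $n$-dimensional quadratic Poincar\'e complexes of finitely generated free, respectively projective, $\Z\Gamma$-modules. Tensoring with the symmetric complex of the circle kills finiteness obstructions and gives a homomorphism
$$
-\times S^1:L^p_n(\Gamma)\to L^h_{n+1}(\Gamma\times\Z).
$$
It takes the surgery obstruction of a normal map to that of its product with $S^1$ \cite{ats,split}.

For $p=3,7$ let $G_p=\langle r,s\mid r^p,s^2,(rs)^2\rangle$ be the dihedral group of order $2p$. Let $\Omega_p$ be the $G_p$-set $\{*\}\sqcup G_p/\langle s\rangle$, which has an even number $p+1$ of points. Put $\pi=G_3\times G_7$. For any group $H$ and either decoration there are \emph{transfers}
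\begin{align*}
t_3=\Z[\Omega_7]\otimes_{G_7}-&:L_n(\pi\times H)\to L_n(G_3\times H),\\
t_7=\Z[\Omega_3]\otimes_{G_3}-&:L_n(\pi\times H)\to L_n(G_7\times H).
\end{align*}
For each orbit one restricts to its stabilizer and then maps the stabilizer to the trivial group. These operations are defined on quadratic complexes with any coefficients, and they commute with $-\times S^1$.

For an 11-dimensional quadratic Poincar\'e complex $C$ over $\F$, put $\chi_{1/2}(C)=\sum_{j\leq5}\dim H_j(C)$ mod 2. The next lemma is classical; compare \cite[Section 5]{KM}.

\begin{lemma}\label{half}
If $C\to D$ is a 12-dimensional quadratic Poincar\'e pair over $\F$, then $\chi(D)\equiv\chi_{1/2}(C)\pmod 2$.
\end{lemma}

\begin{proof}
The exact sequence
$$
H_6(D)\xrightarrow{\iota}H_6(D,C)\to H_5(C)\to H_5(D)\to\cdots
$$
and the duality $H_j(D,C)\cong H^{12-j}(D)$ give $\rank\iota\equiv\chi(D)+\chi_{1/2}(C)$. The map $\iota$ is adjoint to the intersection form on $H^6(D,C)$. This form is a symmetrization, hence alternating, so its rank is even.
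\end{proof}

Define a homomorphism
$$
\kappa:L^h_{11}(G_3)\to\F,\qquad\kappa(C)=\chi_{1/2}(\F[\Omega_3]\otimes_{G_3}C).
$$
It is well defined by Lemma \ref{half}, since $\F[\Omega_3]\otimes_{G_3}-$ multiplies the rank of a free module by 4. We have $\wt K_0(\Z G_3)=0$ \cite[Section 50]{CR}. So $L^h_{11}(G_3)=L^p_{11}(G_3)$, and the formula for $\kappa$ holds for projective complexes too.

Next we recall residues. Let $E$ be an $n$-dimensional quadratic Poincar\'e complex over $\Q\Gamma$, and let $R\subset\Q$ be a subring. An \emph{$R$-model} of $E$ is a quadratic complex $C$ of finitely generated projective $R\Gamma$-modules, not necessarily Poincar\'e, with $\Q\otimes C\simeq E$. Its algebraic boundary $\partial C$ is a rationally contractible quadratic Poincar\'e complex of dimension $n-1$. So $\partial C$ is the orthogonal sum of finitely many primary parts.

\begin{theorem}[{Ranicki \cite[Sections 3.1 and 3.2]{exact}}]\label{localization}
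Let $\ell$ be a prime which is not invertible in $R$. The $\ell$-primary part of $\partial C$ is induced from an $\ell$-primary projective quadratic Poincar\'e complex over $\Z\Gamma$, unique up to homotopy equivalence. Its class
$$
\res_\ell E\in L^p_{n-1}(\Gamma)
$$
does not depend on $R$ or on the model.
\end{theorem}

The first assertion is excision. The second says that the boundary map in the localization sequence of $\Z_{(\ell)}\Gamma\to\Q\Gamma$ is well defined. The following properties are immediate from the construction.
\begin{enumerate}[(a)]
\item If $E$ has a $\Z_{(\ell)}$-model which is Poincar\'e, then $\res_\ell E=0$.
\item If $E$ has a $\Z$-model $C$, then $\sum_\ell\res_\ell E=0$, since $\partial C$ is null-cobordant.
\item Residues commute with transfers and with $-\times S^1$.
\end{enumerate}

\begin{proposition}\label{algebra}
There are $\theta\in L^h_{11}(G_3)$ and $\gamma\in L^h_{13}(\pi\times\Z^2)$ with
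$$
\kappa(\theta)=1,\qquad t_3\gamma=\theta\times T^2,\qquad t_7\gamma=0.
$$
\end{proposition}

\begin{proof}
We regard a quadratic form $(\Lambda,\psi)$ as a 12-dimensional quadratic complex concentrated in degree 6. Its boundary is $\psi+\psi^*:\Lambda\to\Lambda^*$, in degrees 6 and 5.

Consider the self-conjugate idempotent
$$
e_p=\frac{1+s}{2}\Bigl(1-\frac{1+r+\dots+r^{p-1}}{p}\Bigr)\in\Z[\tfrac1{2p}]G_p .
$$
Let $\beta_p$ be the nonsingular quadratic form $\frac12x\overline y$ on $\Q G_pe_p$. Its transfer along $\Omega_p$ is a nonsingular rational form on $\Q[\Omega_p]e_p$. This is the space of $s$-invariant functions on $G_p/\langle s\rangle$ with sum zero. Its dimension is $(p-1)/2$, which is 1 for $p=3$ and 3 for $p=7$.

Consequently $t_7(\beta_3\otimes\beta_7)$ is a nonzero rational multiple of $\beta_7$. Let $\beta$ be a rational multiple of $\beta_3\otimes\beta_7$ with $t_7\beta\cong\beta_7$. Then $t_7\beta$ has the Poincar\'e $\Z_{(3)}$-model $\Z_{(3)}G_7e_7$.

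The form $t_3\beta$ is defined on three copies of the 2-dimensional irreducible representation of $G_3$. Let $J$ be the kernel of the augmentation of $\Z[\frac13][G_3/\langle s\rangle]$. It is a lattice in this representation. It is free over $\Z[\frac13]\langle s\rangle$ and the index of $\langle s\rangle$ is invertible, so $J$ is projective over $\Z[\frac13]G_3$. Embed $J^3$ as a lattice in the module of $t_3\beta$, and multiply the embedding by an integer to clear the denominators of the form. This gives a $\Z[\frac13]$-model $(\Lambda,\psi)$ of $t_3\beta$. Define
$$
\theta=-\sum_{\ell\neq3}\res_\ell(t_3\beta).
$$

The odd primary parts of $\partial\Lambda$ are contractible mod 2. So $\kappa(\theta)$ is the semicharacteristic of $\F[\Omega_3]\otimes_{G_3}\partial\Lambda$. Since $\Lambda$ is projective, $\F[\Omega_3]\otimes_{G_3}\Lambda$ has the same dimension as $\Q[\Omega_3]\otimes_{G_3}\Lambda$, namely 3. The differential is an alternating form on this space, so its cokernel has odd dimension. Thus $\kappa(\theta)=1$.

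The complex $E=\beta\times S^1$ over $\Q[\pi\times\Z]$ is homotopy equivalent to a finite free complex. Clearing denominators gives a $\Z$-model of $E$, and hence of $t_3E$. Put
$$
\alpha=\res_3E\in L^p_{12}(\pi\times\Z).
$$
By (a) and (c), $t_7\alpha=\res_3(t_7\beta)\times S^1=0$. By (b) and (c),
$$
t_3\alpha=\res_3(t_3E)=-\sum_{\ell\neq3}\res_\ell(t_3\beta\times S^1)=\theta\times S^1
$$
in $L^p_{12}(G_3\times\Z)$. Take $\gamma=\alpha\times S^1$.
\end{proof}

\begin{remark}
The torus is essential. An element of $L^h_{11}(\pi)$ killed by $t_7$ is also killed by $\kappa t_3$, because the semicharacteristic with coefficients in $\F[\Omega_3\times\Omega_7]$ can be computed from either transfer. What escapes this argument is a rational module which has no projective lattice over $\Z\pi$. Such modules are the source of $K_{-1}(\Z\pi)$ in Carter's computation \cite{Carter}.
\end{remark}

\section{Dissected manifolds}\label{sec:dissected}

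Our Euler spaces are assembled from four manifolds, indexed by the subsets $\sigma\subset\{3,7\}$. Put $G_\sigma=\prod_{p\in\sigma}G_p$. If $Y$ carries a principal $G$-bundle and $\Theta$ is a $G$-space, write $Y[\Theta]$ for the associated bundle.

\begin{definition}
An $n$-dimensional \emph{dissected manifold} $\bY$ consists of compact oriented PL manifolds with corners $Y_\emptyset,Y_3,Y_7,Y_{37}$, where $Y_\sigma$ has dimension $n-|\sigma|$ and carries a principal $G_\sigma$-bundle. The boundaries are divided into faces
$$
\partial Y_\sigma=\partial_0Y_\sigma\cup\bigcup_{p\notin\sigma}Y_{\sigma\cup p}[\Omega_p],
$$
compatibly with the bundles and, with the usual signs, the orientations. The faces $Y_3[\Omega_3]$ and $Y_7[\Omega_7]$ meet in $Y_{37}[\Omega_3\times\Omega_7]$, and $\partial_0Y_\sigma$ meets $Y_{\sigma\cup p}[\Omega_p]$ in $(\partial_0Y_{\sigma\cup p})[\Omega_p]$. The faces $\partial_0Y_\sigma$ form a dissected manifold $\partial_0\bY$.
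\end{definition}

To assemble the pieces we need a closed manifold $Z$ of odd Euler characteristic, and Euler spaces $\Theta_p$ with $G_p$-action and boundary $\Omega_p\times Z$. We allow two choices.
\begin{enumerate}[(i)]
\item $Z$ is a point and $\Theta_p=c\Omega_p$.
\item $Z=\mathbb{CP}^2$ and $\Theta_p=c\bigl((\Omega_p\times Z)\sqcup\partial H_p\bigr)\cup H_p$. Here $H_p$ is the boundary connected sum of $3(p+1)/2$ copies of $S^1\times D^4$, with trivial action.
\end{enumerate}
In case (ii), $\Theta_p$ is an oriented 5-dimensional pseudomanifold with one singular point, whose link has Euler characteristic 2. So its interior is an integral Euler space.

\begin{definition}
The \emph{realization} of $\bY$ is
$$
|\bY|=Y_{37}[\Theta_3\times\Theta_7]\cup Y_3[\Theta_3\times Z]\cup Y_7[Z\times\Theta_7]\cup(Y_\emptyset\times Z\times Z),
$$
glued along the faces by means of $\partial\Theta_p=\Omega_p\times Z$.
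\end{definition}

Away from the collared subspace $|\partial_0\bY|$, the realization is locally an open subset of $\R^{n-2}\times\mathring\Theta_3\times\mathring\Theta_7$. So it is an Euler space with boundary $|\partial_0\bY|$. In case (ii) it is an orientable pseudomanifold with integral Euler interior. Counting the pieces gives
\begin{equation}\label{count}
\chi|\bY|=\sum_\sigma\chi(Y_\sigma)\,\chi(Z)^{2-|\sigma|}\prod_{p\in\sigma}\chi(\Theta_p,\partial\Theta_p).
\end{equation}

\begin{example}\label{link}
Embed a finite 2-complex with fundamental group $G_3$ in $\R^5$, and one with fundamental group $G_7$ in $\R^6$. Let $M_3$ and $M_7$ be the boundaries of regular neighborhoods, so that $\pi_1M_p=G_p$. The cover $M_p[\Omega_p]$ bounds the corresponding cover of the neighborhood. By surgeries on 0- and 1-spheres, it bounds a connected, simply connected, oriented manifold $P_p$. Put
$$
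F_{37}=M_3\times M_7,\quad F_3=M_3\times P_7,\quad F_7=P_3\times M_7,\quad F_\emptyset=P_3\times P_7.
$$
This is an 11-dimensional dissected manifold $\bF$ with $\partial_0\bF=\emptyset$ and $\pi_1F_\sigma=G_\sigma$. Let $F=|\bF|$.

Since $M_3$ bounds, $\chi(M_3)$ is even, and $\chi(P_3)=2\chi(M_3)$. By \eqref{count}, $\chi(F)$ is a multiple of
$$
\chi(M_3)\bigl(2\chi(Z)+\chi(\Theta_3,\partial\Theta_3)\bigr).
$$
So $\chi(F)$ is even. In case (ii) we have $\chi(\Theta_3,\partial\Theta_3)=-6$, and $\chi(F)=0$.
\end{example}

A \emph{normal map} $f:\bN\to\bY$ consists of degree one normal maps $f_\sigma:N_\sigma\to Y_\sigma$ which respect the principal bundles, the faces, and their identifications. If $f_\sigma$ is a homotopy equivalence on the boundary, it has a surgery obstruction $o(f_\sigma)\in L^h_*(\pi_1Y_\sigma)$. The next lemma lets us work on one piece at a time, as in \cite{BQ}.

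\begin{lemma}\label{modify}
Let $B$ be a normal bordism, relative to the boundary, from $f_\sigma$ to $f'_\sigma$. Then $f'_\sigma$ is part of a normal map $f':\bN'\to\bY$ with the following properties.
\begin{enumerate}
\item $f'=f$ on $\partial_0\bN$ and on the pieces $N_\tau$ with $\tau\not\subset\sigma$.
\item $N'_{\sigma-p}=N_{\sigma-p}\cup B[\Omega_p]$ for $p\in\sigma$, and $B[\Omega_p]$ maps to a collar.
\item $|\bN|$ and $|\bN'|$ are cobordant as Euler spaces over $|\bY|$, relative to the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions 1 and 2 define all the pieces, except for $N'_\emptyset$ when $\sigma=\{3,7\}$. In that case attach $B[\Omega_3\times\Omega_7]\times[-1,1]$ to $N_\emptyset$ along a bicollar of the corner $N_{37}[\Omega_3\times\Omega_7]$ in $\partial N_\emptyset$. The new corner is $N'_{37}[\Omega_3\times\Omega_7]\times0$. Up to collars, the faces on its two sides are $N'_3[\Omega_3]$ and $N'_7[\Omega_7]$. The same construction applied to the product bordism of $Y_\sigma$ only adds collars to $\bY$. This defines $f'$.

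Let $N_\sigma[\Theta]$ be the $\sigma$-piece of $|\bN|$. Attach $B[\Theta]$ to $|\bN|\times I$ along $N_\sigma[\Theta]\times1$, after shrinking $N_\sigma$ away from its boundary. The result has the same local models as a realization, so it is an Euler space with boundary. At the upper end, $N_\sigma[\Theta]$ has been replaced by $N'_\sigma[\Theta]\cup B[\partial\Theta]$. Up to collars this end is $|\bN'|$.
\end{proof}

\section{Surgery on the dissection}\label{sec:surgery}

We use the following results about compact oriented PL manifolds of dimension at least 6.
\begin{itemize}
\item A normal map which is a homotopy equivalence on the boundary is normally bordant to a homotopy equivalence, relative to the boundary, if its obstruction in $L^h$ vanishes. For connected $Y$, every element of $L^h_{\dim Y+1}(\pi_1Y)$ is the obstruction of a normal bordism, relative to the boundary, from the identity of $Y$ to a homotopy equivalence \cite[Sections 5, 6 and 17D]{Wall}.
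\item $L_{11}(1)=0$, and $L^h_{14}(\Z^2)=L_{12}(1)\oplus L_{14}(1)=\Z\oplus\Z/2$. The generators are the product of $T^2$ with the normal map from the Milnor manifold to $S^{12}$, and the Kervaire normal map $S^7\times S^7\to S^{14}$ \cite{KM,Shaneson}.
\item The product of an $h$-cobordism with a circle is an $s$-cobordism. A product structure on the side of an $s$-cobordism extends to a PL product structure on the whole \cite[Chapter 6]{RS}.
\end{itemize}

\begin{proposition}\label{cobordism}
Let $F$ be as in Example \ref{link}. There is a compact Euler space $V$ with boundary $F\sqcup F'$ such that $V$ is trivial over $T^3$ and $\chi(V)$ is odd.
\end{proposition}

\begin{proof}
Let $\theta$ and $\gamma$ be as in Proposition \ref{algebra}.

\medskip\noindent
1. We construct a normal map $\bV\to\bF\times I$ with $\partial_0\bV=\bF\sqcup\bF'$, which is the identity on $\bF$ and a homotopy equivalence on every piece of $\bF'$.

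Put $V_{37}=F_{37}\times I$ and $V_7=F_7\times I$. Let $V_3\to F_3\times I$ realize $\theta$. It is the identity on $F_3\times0\cup\partial F_3\times I$ and a homotopy equivalence $F_3'\to F_3$ at the other end. Now
$$
F_\emptyset\cup V_3[\Omega_3]\cup V_7[\Omega_7]\longrightarrow F_\emptyset\times0\cup\partial F_\emptyset\times I
$$
is a normal map to a simply connected 11-manifold, and it is a homotopy equivalence on the boundary. Since $L_{11}(1)=0$, it is normally bordant, relative to the boundary, to a homotopy equivalence $F'_\emptyset\to F_\emptyset$. Let $V_\emptyset\to F_\emptyset\times I$ be such a bordism, and put $V=|\bV|$ and $F'=|\bF'|$. We remain free to change $V_\emptyset$ by connected sum with Milnor manifolds of either orientation.

\medskip\noindent
2. We show that $\chi(V)$ is odd, for any choice of $V_\emptyset$.

For $\sigma\neq\emptyset$ we have $\chi(V_\sigma)=\chi(F_\sigma)$. Only $V_3$ needs comment: it has odd dimension, so its Euler characteristic is half that of its boundary. Let $C\to D$ be the quadratic kernel pair of $V_\emptyset\to F_\emptyset\times I$, reduced mod 2. On the boundary this map is a homotopy equivalence on every corner and on every face except $V_3[\Omega_3]$. So $C$ is the mod 2 transfer of the kernel of $V_3\to F_3\times I$. By Lemma \ref{half},
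$$
\chi(V_\emptyset)-\chi(F_\emptyset)=\chi(D)\equiv\chi_{1/2}(C)=\kappa(\theta)=1.
$$
Since $\chi(Z)$ is odd and $\chi(F)$ is even, \eqref{count} shows that $\chi(V)$ is odd.

\medskip\noindent
3. We change $f:\bV\times T^2\to\bF\times I\times T^2$ into a homotopy equivalence on every piece.

The map $f_{37}$ is the identity of a 12-manifold with fundamental group $\pi\times\Z^2$. Let $B$ be a normal bordism from $f_{37}$ to a homotopy equivalence, with obstruction $\pm\gamma$, and apply Lemma \ref{modify}. Since $P_7$ is simply connected, the inclusion of each component of $F_{37}[\Omega_7]$ in $F_3$ induces the projection to $G_3$ on fundamental groups. The same holds with 3 and 7 exchanged. By additivity of surgery obstructions, the new normal map has
$$
o(f'_3)=\theta\times T^2\pm t_3\gamma,\qquad o(f'_7)=\pm t_7\gamma.
$$
For the right choice of sign both vanish. Apply Lemma \ref{modify} twice more to make these two pieces homotopy equivalences.

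The last piece is now a homotopy equivalence on its boundary, with an obstruction in $L^h_{14}(\Z^2)=\Z\oplus\Z/2$. It was obtained from $V_\emptyset\times T^2$ by attaching manifolds along the boundary. So we can kill the first component by adding Milnor manifolds to $V_\emptyset$ in step 1. We kill the second by a connected sum of the last piece with $S^7\times S^7$. This is a trivial surgery, so it too changes the realization by an Euler cobordism over $T^2$. Finally, do surgery on the last piece.

We obtain $\bW\to\bF\times I\times T^2$, which is a homotopy equivalence on every piece, with $\partial_0\bW=(\bF\sqcup\bF')\times T^2$. Moreover $|\bW|$ and $V\times T^2$ are cobordant as Euler spaces over $T^2$, relative to the boundary.

\medskip\noindent
4. Each $W_\sigma$ is an $h$-cobordism from $F_\sigma\times T^2$ to $F'_\sigma\times T^2$, so $W_\sigma\times S^1$ is an $s$-cobordism. Choose a product structure on $W_{37}\times S^1$. Lift it to the covers and extend it over $W_3\times S^1$ and $W_7\times S^1$. Lift these in turn and extend over $W_\emptyset\times S^1$. The product structures lift to the principal bundles, and together they give a PL homeomorphism
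$$
F\times T^3\times I\cong|\bW|\times S^1
$$
which is the identity at the end $0$. At the end $1$ it is a PL homeomorphism $h:F\times T^3\to F'\times T^3$. Let $U$ be the product of the cobordism in step 3 with $S^1$. Then $h$, $U$ and the map $U\to T^3$ show that $V$ is trivial over $T^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $i\geq2$ and put $X=\Sigma F\times S^i$. Since $\chi(F)$ is even, $\Sigma F$ is a connected Euler space of even Euler characteristic. So $w_i(X)=0$ by Example \ref{product}. The cobordism of Proposition \ref{cobordism} is trivial over $T^{i+1}$. By Proposition \ref{reduction}, $X$ is homeomorphic to a compact Euler space $X'$ with $w_i(X')\neq0$.

In case (i), $\dim F=11$, so $\dim X=i+12$. In case (ii), $F$ is a 19-dimensional orientable pseudomanifold and an integral Euler space with $\chi(F)=0$. Then $X$ is an orientable pseudomanifold and an integral Euler space of dimension $i+20$. These properties are topological, so $X'$ has them too.
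\end{proof}

\begin{thebibliography}{BBD82}

\bibitem[Aki75]{Akin}
E.~Akin.
Stiefel--Whitney homology classes and bordism.
{\em Trans. Amer. Math. Soc.}, 205:341--359, 1975.

\bibitem[AH77]{AH}
D.~R. Anderson and W.-C. Hsiang.
The functors $K_{-i}$ and pseudo-isotopies of polyhedra.
{\em Ann. of Math. (2)}, 105:201--223, 1977.

\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
Faisceaux pervers.
{\em Ast\'erisque}, 100, 1982.

\bibitem[BQ75]{BQ}
W.~Browder and F.~Quinn.
A surgery theory for $G$-manifolds and stratified sets.
In {\em Manifolds, Tokyo 1973}, pages 27--36. Univ. Tokyo Press, 1975.

\bibitem[Car80]{Carter}
D.~W. Carter.
Lower $K$-theory of finite groups.
{\em Comm. Algebra}, 8:1927--1937, 1980.

\bibitem[CR87]{CR}
C.~W. Curtis and I.~Reiner.
{\em Methods of representation theory, Vol. II}.
Wiley, 1987.

\bibitem[Dav83]{Davis}
J.~F. Davis.
The surgery semicharacteristic.
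{\em Proc. London Math. Soc. (3)}, 47:411--428, 1983.

\bibitem[DR22]{DR}
J.~F. Davis and C.~Rovi.
Chain duality for categories over complexes.
arXiv:2204.01946, 2022.

\bibitem[FM81]{FM}
W.~Fulton and R.~MacPherson.
Categorical framework for the study of singular spaces.
{\em Mem. Amer. Math. Soc.}, 31(243), 1981.

\bibitem[FM97]{FuMc}
J.~H.~G. Fu and C.~McCrory.
Stiefel--Whitney classes and the conormal cycle of a singular variety.
{\em Trans. Amer. Math. Soc.}, 349:809--835, 1997.

\bibitem[Gor84]{Goresky}
M.~Goresky.
Intersection homology operations.
{\em Comment. Math. Helv.}, 59:485--505, 1984.

\bibitem[GM83]{GM}
M.~Goresky and R.~MacPherson.
Intersection homology II.
{\em Invent. Math.}, 72:77--129, 1983.

\bibitem[GP89]{GP}
M.~Goresky and W.~Pardon.
Wu numbers of singular spaces.
{\em Topology}, 28:325--367, 1989.

\bibitem[HT72]{HT}
S.~Halperin and D.~Toledo.
Stiefel--Whitney homology classes.
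{\em Ann. of Math. (2)}, 96:511--525, 1972.

\bibitem[KS90]{KS}
M.~Kashiwara and P.~Schapira.
{\em Sheaves on manifolds}.
Springer, 1990.

\bibitem[KM63]{KM}
M.~A. Kervaire and J.~W. Milnor.
Groups of homotopy spheres I.
{\em Ann. of Math. (2)}, 77:504--537, 1963.

\bibitem[Lee73]{Lee}
R.~Lee.
Semicharacteristic classes.
{\em Topology}, 12:183--199, 1973.

\bibitem[MS85]{MS}
A.~Matsui and H.~Sato.
Stiefel--Whitney homology classes and homotopy type of Euler spaces.
{\em J. Math. Soc. Japan}, 37:437--453, 1985.

\bibitem[Mil61]{Milnor}
J.~Milnor.
Two complexes which are homeomorphic but combinatorially distinct.
{\em Ann. of Math. (2)}, 74:575--590, 1961.

\bibitem[Ran80]{ats}
A.~A. Ranicki.
The algebraic theory of surgery I, II.
{\em Proc. London Math. Soc. (3)}, 40:87--192, 193--283, 1980.

\bibitem[Ran81]{exact}
A.~A. Ranicki.
{\em Exact sequences in the algebraic theory of surgery}.
Princeton Univ. Press, 1981.

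\bibitem[Ran86]{split}
A.~A. Ranicki.
Algebraic and geometric splittings of the $K$- and $L$-groups of polynomial extensions.
In {\em Transformation groups, Pozna\'n 1985}, Lecture Notes in Math. 1217, pages 321--363. Springer, 1986.

\bibitem[Ran92]{bluebook}
A.~A. Ranicki.
{\em Algebraic $L$-theory and topological manifolds}.
Cambridge Univ. Press, 1992.

\bibitem[RS72]{RS}
C.~P. Rourke and B.~J. Sanderson.
{\em Introduction to piecewise-linear topology}.
Springer, 1972.

\bibitem[Sha69]{Shaneson}
J.~L. Shaneson.
Wall's surgery obstruction groups for $G\times\Z$.
{\em Ann. of Math. (2)}, 90:296--334, 1969.

\bibitem[Sul71]{Sullivan}
D.~Sullivan.
Combinatorial invariants of analytic spaces.
In {\em Proceedings of Liverpool Singularities Symposium I}, Lecture Notes in Math. 192, pages 165--168. Springer, 1971.

\bibitem[Tay77]{Taylor}
L.~R. Taylor.
Stiefel--Whitney homology classes.
{\em Quart. J. Math. Oxford (2)}, 28:381--387, 1977.

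\bibitem[Tho54]{Thom}
R.~Thom.
Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables.
{\em Comment. Math. Helv.}, 28:17--86, 1954.

\bibitem[Vel83]{Veljan}
D.~Veljan.
Axioms for Stiefel--Whitney homology classes of some singular spaces.
{\em Trans. Amer. Math. Soc.}, 277:285--305, 1983.

\bibitem[Wal99]{Wall}
C.~T.~C. Wall.
{\em Surgery on compact manifolds}.
Amer. Math. Soc., second edition, 1999.

\end{thebibliography}

\end{document}
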